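# Non-trivial Floyd boundary without relative hyperbolicity, and an aperiodic CAT(0) square complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Olshanskii, Osin and Sapir asked whether a finitely generated group with non-trivial Floyd boundary must be relatively hyperbolic. We show that the answer is no, even for groups acting geometrically on CAT(0) square complexes. Our group has non-trivial boundary for every polynomial Floyd function. It is not hyperbolic and contains no $\mathbb Z^2$, so Gromov's flat closing problem has a negative answer for square complexes. A second, finitely generated example has non-trivial boundary for exponential Floyd functions.

## 1. Introduction

A *Floyd function* is a positive, non-increasing, summable function $f$ on $\mathbb Z_{\ge0}$ with $f(n)/f(n+1)$ bounded. In a connected locally finite graph, give length $f(n)$ to each edge at distance $n$ from a base vertex. The points added by metric completion form the *Floyd boundary* $\partial_f$ [Fl]. It is *non-trivial* if it has at least three points.

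Gerasimov [Ge] proved that non-elementary relatively hyperbolic groups have non-trivial boundary for $f(n)=\lambda^n$, with $\lambda$ close to $1$. Gerasimov and Potyagailo [GP] used this to prove that relative hyperbolicity pulls back under quasi-isometric embeddings. Olshanskii, Osin and Sapir asked about the converse of Gerasimov's theorem [OOS, Problem 7.11]:

> Is a finitely generated group with non-trivial Floyd boundary hyperbolic relative to a collection of proper subgroups?

This is stated as a conjecture in [Ya] and asked again in [Le]. The best previous results pointed towards a positive answer.

- Such a group acts on its boundary as a convergence group (Karlsson [Ka]) and is acylindrically hyperbolic (see [Su]).
- Thick groups, the main known class of groups that are not relatively hyperbolic, have trivial boundary (Levcovitz [Le]).
- Das and Mj [DM] constructed groups that have a weaker separation property and are not relatively hyperbolic, but their Floyd boundary is a point.

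To my knowledge no counterexample was known for any Floyd function.

**Theorem A.** *There is a group $G$, acting properly and cocompactly on a CAT(0) square complex, such that:*

1. *$\partial_fG$ is non-trivial for $f(n)=(1+n)^{-\alpha}$, for every $\alpha>1$ and every finite generating set;*
2. *$G$ is not hyperbolic relative to any collection of proper subgroups;*
3. *$G$ is not hyperbolic and contains no subgroup isomorphic to $\mathbb Z^2$.*

In particular $G$ is finitely presented, and Floyd's original exponent $\alpha=2$ is covered.

Part 3 concerns Gromov's flat closing problem [Gr, 6.B₃], which asks whether every non-hyperbolic CAT(0) group contains $\mathbb Z^2$. Martelli [Ma] gave a four-dimensional counterexample, with a computer-assisted proof. For cube complexes, Sageev and Wise [SW] obtained positive results under additional hypotheses. I know of no earlier counterexample in dimension two, or among cube complexes of any dimension.

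Faster decay of $f$ makes non-triviality a stronger condition. The conjecture fails even at the fastest permitted rate.

**Theorem B.** *There is a finitely generated group $\Gamma$ that is not hyperbolic relative to any collection of proper subgroups and has the following property. For every Floyd function $f$, including $f(n)=\lambda^n$, the boundary $\partial_f\Gamma$ is non-trivial for some finite generating set.*

Both groups have torsion. I do not know whether $G$ is virtually torsion-free, or whether Theorem B holds for some finitely presented group.

The complex in Theorem A contains a magnified copy of itself, and local rules force every flat plane into a translate of this copy. This follows the idea of hierarchical tilings [Ro, Mo], whose relevance to flat closing goes back to [Gr, KP]. Some translates share a line, and this rules out relative hyperbolicity. The growing finite subgroups in Theorem B are in the spirit of Dunwoody's inaccessible group [Du].

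### Results used

Besides standard CAT(0) and cubical geometry, we use the following.

**(T1)** A finite non-positively curved piecewise Euclidean complex of groups is developable, and its simply connected development is CAT(0) [BH, II.12.28, III.C.4.17].

**(T2)** Take a quotient of a free product of two finite groups by one $C'(1/6)$ relator. Every non-trivial element of the kernel contains more than half of a cyclic conjugate of the relator or its inverse [LS, V.9]. The quotient is hyperbolic and cocompactly cubulated [MS], hence residually finite [Ag].

**(T3)** Let $\Pi$ be finitely generated and virtually free, and let $\{X,Y\}$ be an almost malnormal pair of finitely generated subgroups. There are finite-index subgroups $\dot X\le X$ and $\dot Y\le Y$ such that $\Pi/\langle\!\langle X_1,Y_1\rangle\!\rangle$ is residually finite whenever $X_1\le\dot X$ and $Y_1\le\dot Y$ are finite-index normal subgroups of $X$ and $Y$. This is a case of Wise's malnormal special quotient theorem [Wi, AGM].

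**(T4)** In a finitely generated relatively hyperbolic group [DS, Os]:

- peripheral subgroups are almost malnormal;
- for each $r$, the $r$-neighbourhoods of distinct peripheral cosets have uniformly bounded intersections;
- uniformly quasi-isometrically embedded Euclidean planes lie in uniform neighbourhoods of peripheral cosets;
- every $\mathbb Z^2$ is conjugate into a peripheral subgroup.

The action on the Bowditch boundary is a convergence action and is cocompact on pairs of distinct points (see [GP]).

## 2. The square complex

### 2.1 The pattern

Let $\sigma$ be a square with sides $W,E,S,N$. In the standard grid of $\mathbb R^2$, the line $x=i$ has type $W$ for even $i$ and type $E$ for odd $i$. The line $y=j$ has type $S$ for even $j$ and type $N$ for odd $j$. An edge has the type of its line, and a vertex has the type of a corner of $\sigma$.

The *pattern* is a square $[0,D]^2$, with $D$ odd, whose non-boundary edges are labelled. We read a label when crossing its edge rightwards or upwards, and its inverse when crossing the other way. The *height* of a vertex is its $y$-coordinate.

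Edges with two interior endpoints are labelled by distinct symbols, called *letters*. The other labelled edges are *spokes*. A spoke of type $s$ ending on side $s'$ is labelled by a non-trivial element of a finite group $A_{ss'}$.

Let $s',s''$ be the sides adjacent to $s$. The product of the spoke labels along $s$ is the *side word* of $s$, an element of $A_{s's}*A_{s''s}$. We arrange the following.

**(M)** There is a finite quotient $M_s$ of $A_{s's}*A_{s''s}$ that kills the side word, but kills no non-trivial element of syllable length at most $6$.

*The side $S$.* Let $A_{ES}=\langle a,a'\rangle$ and $A_{WS}=\langle b,b'\rangle$ be dihedral groups of order $200$, generated by the involutions shown. Choose a finite quotient $M_S$ of their free product that kills no non-trivial element of syllable length at most $6$. Put
$$\kappa=|M_S|,\qquad q=2\kappa+1,\qquad D=q^2.$$
Label the spoke at $(x,0)$ by $a$ for odd $x$ and by $b$ for even $x$, adding a prime exactly when $q\mid x$. Set
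$$h=(ab)^\kappa,\qquad t=ha'h^{-1}b'. \tag{1}$$
The side word is $t^\kappa h$, which dies in $M_S$.

*A side $s\ne S$.* Let $A_{s's}$ be a finite quotient of the free group on the spokes of type $s'$ ending on $s$, in which no non-trivial reduced word of length at most $20$ dies. Label these spokes by their images, and do the same for $s''$. The side word is $C'(1/6)$, since its pieces have at most two syllables. So (T2) provides $M_s$.

Apart from $a,a',b,b'$, all labels and inverse labels in the pattern are distinct.

### 2.2 Edge groups

The *base factors* for the side $s$ are $A_{ss'}$, $A_{ss''}$, and the infinite cyclic groups generated by the letters of type $s$. Assign to them the subgroups $A_{s's}$, $A_{s''s}$ and $1$ of $M_s$, respectively.

Let $\widetilde B_s$ be the free product of copies $U^m$ of the base factors $U$, with one copy for each right coset of the assigned subgroup in $M_s$. We identify $U$ with $U^1$. The group $M_s$ acts on $\widetilde B_s$ by permuting the copies, and we write $\xi\mapsto\xi^m$. The stabiliser of a base factor is its assigned subgroup, which fixes it pointwise.

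The edge group $B_s$ will be the quotient of $\widetilde B_s$ by a characteristic subgroup of finite index. Since $\widetilde B_s$ is finitely generated and virtually free, this subgroup can be chosen inside any given finite-index subgroup and disjoint from any finite set of non-trivial elements. We impose finitely many such conditions.

The first is that $\widetilde B_s\to B_s$ be injective on products of at most four $M_s$-translates of letters, inverse letters and elements of finite base factors. We may therefore compare such products by their free product normal forms.

A non-trivial element of $A_{ss'}\le B_s$ is a *pivot* at vertices of type $ss'$. No element is a pivot at both ends of an edge.

### 2.3 Vertex groups

Fix a corner, with vertical side $s$ and horizontal side $s'$. Write $B=B_s$, $B'=B_{s'}$, $A=A_{ss'}$ and $A'=A_{s's}$. The groups
$$X=B\rtimes A',\qquad Y=B'\rtimes A$$
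both contain $C=A\times A'$.

At a vertex, denote the labels of the lower, upper, left and right edges by $u,u',w,w'$. Let $\widehat P$ be the quotient of $X*_CY$ by the relations
$$uw'=wu', \tag{2}$$
one for each interior vertex of the pattern of the given type.

A *star* is a solution $(u,u',w,w')$ of (2) with $u,u'\in B\setminus\{1\}$ and $w,w'\in B'\setminus\{1\}$. The two reflections take it to $(u^{-1},u'^{-1},w',w)$ and $(u',u,w^{-1},w'^{-1})$. A *pattern star* is a star occurring in the pattern, up to reflections. The *variants* of a star are
$$\bigl(\alpha^{-1}u^\beta\alpha',\ \ \alpha^{-1}u'^{\beta'}\alpha',\ \ \beta^{-1}w^\alpha\beta',\ \ \beta^{-1}w'^{\alpha'}\beta'\bigr), \tag{3}$$
where $\alpha,\alpha'\in A$ and $\beta,\beta'\in A'$.

Repeated labels give one more kind of star. Two distinct pattern stars $(u,u_i',w_i,w_i')$, $i=1,2$, with the same $u\in\{a,a',b,b'\}$ give the *junction*
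$$(u_1',\ u_2',\ w_1^{-1}w_2,\ w_1'^{-1}w_2').$$
Both pattern stars come from height $1$. The vertical labels of a junction are letters or inverse letters. Each horizontal label has two syllables, neither of which is a pivot at this vertex.

**Lemma 2.1.** *The groups $B_s$ can be chosen so that the following holds at every corner. There is a finite quotient $P$ of $\widehat P$ in which $X$ and $Y$ embed, $B\cap B'=1$, and every star is of one of these kinds:*

- **(H)** *$u=u'$ is a pivot, and $w'=w^u$;*
- **(V)** *$w=w'$ is a pivot, and $u'=u^w$;*
- **(R)** *a variant of a pattern star;*
- **(J)** *a variant of a junction.*

*Proof. Step 1: a CAT(0) complex for $\widehat P$.* Start with the segment of groups for $X*_CY$. Attach a Euclidean square with trivial group along each relator. In coset notation its sides are $C,uC,uw'C,wC$.

If $u\in\{a,a',b,b'\}$, cut the square along the diagonal from $Y$ to $uY$. Identify all the triangles $(Y,X,uY)$ having the same $u$, and let the involution $u$ act on this triangle by reflection. The resulting complex of groups still has fundamental group $\widehat P$.

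The link at $X$ has vertex set $X/C$, with one orbit of edges $\{xC,x\ell C\}$ for each vertical label $\ell$ in the relators. The link at $Y$ has vertices $Y/C$, with similar edges for the horizontal labels of uncut squares. It also has a free orbit of vertices for each diagonal. The vertex for the diagonal from $Y$ to $uY$ is adjacent to $C$, and to $wC$ and $w'C$ for each relator containing $u$.

In both links, the quotient graph of groups has fundamental group the free product of $C$ and one cyclic group for each label. This cyclic group has order two for $a,a',b,b'$ and is infinite otherwise. A cycle of length at most $20$ would give a non-trivial element of this free product, involving at most $20$ labels, that dies in $X$ or $Y$.

No such element dies in $\widetilde X=\widetilde B_s\rtimes A'$ or $\widetilde Y=\widetilde B_{s'}\rtimes A$. Indeed, in each of these groups $C$ and the other base factors generate their free product, and the spoke labels have no further relations of length at most $20$. There are only finitely many such elements, so we can require them all to survive in $X$ and $Y$.

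The links now have girth greater than $20$, and all angles are at least $\pi/4$. By (T1), $X$ and $Y$ embed in $\widehat P$, and the development $Z$ is CAT(0). The same holds for the group $\widetilde P$ defined using $\widetilde X,\widetilde Y$ in place of $X,Y$.

*Step 2: stars in $\widehat P$.* Take a reduced disc diagram for an embedded cycle of length at most $4$ in $Z$. The boundary contributes less than $4\pi$ to the total curvature $2\pi$. Each interior vertex contributes at most $2\pi-21\pi/4<-2\pi$. So there are no interior vertices.

It follows that there are no bigons, whence $X\cap Y=C$ and $B\cap B'=1$. It also follows that every $4$-cycle without diagonal edges bounds a square, or two triangles sharing a diagonal.

Consider a star. If $u\in A$, then (2) gives $w^{-1}(uw'u^{-1})=u'u^{-1}\in B\cap B'$, so the star is of kind (H). The other cases with a pivot are symmetric.

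If there is no pivot, then $C,uC,uw'C,wC$ is an embedded $4$-cycle. It is therefore a translate of the cycle of a pattern star or a junction. Changing the four coset representatives, while keeping consecutive quotients in $B$ and $B'$, gives exactly (3).

*Step 3: a finite quotient.* The letters generate a free factor of the virtually free group $\widetilde X*_C\widetilde Y$. Each relator contains a letter that occurs once in it and in no other relator at this corner. Eliminating these letters shows that $\widetilde P$ is virtually free.

The pair $\{\widetilde X,\widetilde Y\}$ is almost malnormal in $\widetilde P$. Indeed, a subgroup fixing two vertices of the CAT(0) development fixes a non-vertex point, and so is finite. By (T3), we can require $\widehat P$ to be residually finite. Each $B_s$ has received finitely many conditions from its two corners, so all choices can be made together.

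Finally, take a finite quotient $P$ that is injective on $XY\cup YX$. It has the same stars as $\widehat P$. ∎

### 2.4 The group and its self-embedding

Let $G$ be the fundamental group of the square of finite groups with trivial face group, edge groups $B_s$, and the four vertex groups of Lemma 2.1. The links are simple bipartite graphs. By (T1), the development $K$ is a locally finite CAT(0) square complex, and $G$ acts properly and cocompactly on it.

The action on squares is simply transitive. The squares $g\sigma$ and $g'\sigma$ share their side of type $s$ exactly when $g^{-1}g'\in B_s$.

A *flat region* is a type-preserving cellular map to $K$ from a product of two intervals in the grid, such that adjacent squares have distinct images. The intervals may be infinite. The map is locally isometric, hence a convex embedding. A *row* is a flat strip of width one.

Label an interior edge of a flat region by $g^{-1}g'$ when it is crossed from $g\sigma$ to $g'\sigma$. Then flat regions, up to $G$, correspond to labellings with a star at each interior vertex. In particular, rows show that $\langle B_W,B_E\rangle=B_W*B_E$.

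The pattern defines a flat $D\times D$ square with $\sigma$ in its lower left corner. Let $g_c\sigma$ be the unit square in its corner $c$. Define $\theta$ on the vertex group at $c$ by $\theta(p)=g_cpg_c^{-1}$.

The spoke labels along $s$ normalise $B_s$, and their product centralises it by (M). So the two definitions of $\theta$ on $B_s$ agree, and we obtain an endomorphism $\theta$ of $G$. Moreover, $\theta(B_s)$ is the stabiliser of every edge on side $s$ of the large square.

Stretching $\sigma$ over the large square therefore extends to a map $\Theta:K\to K$ with $\Theta g=\theta(g)\Theta$. Subdivide each square of the domain into $D^2$ squares. At an original vertex, $\Theta$ induces an isomorphism of links. At a new vertex, the link is complete bipartite, and it embeds because $B\cap B'=1$. Its image is a full subgraph, since the links of $K$ are simple and bipartite.

Thus $\Theta$ is a convex embedding that multiplies distances by $D$, and $\theta$ is injective. A *copy of level $k$* is a subcomplex $g\Theta^k(K)$. A *block of level $k$* is a square $g\Theta^k(\sigma)$. If no level is mentioned, it is $1$.

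Blocks of high level are arbitrarily large flat squares. By compactness $K$ contains a flat plane. By transitivity every square lies in a flat plane, and hence so does every block of every level.

## 3. The flats of $K$

Reflect the pattern repeatedly in its sides to obtain the *mirror pattern* in the plane. Its *side lines*, $x\in D\mathbb Z$ and $y\in D\mathbb Z$, are unlabelled.

An *alignment* of a flat region is a type-preserving isometric placement of it in the mirror pattern. An interior vertex is *exact* for an alignment if it lies on no side line and its four labels agree with the mirror pattern. A *domino* is a pair of adjacent vertices that are exact for one alignment.

**Observation 3.1.** *Let $\varepsilon$ be an edge at an interior vertex $z$ of a flat region. Suppose its label is a letter, an inverse letter, or a pivot at its other end. Then one of the following holds.*

1. *The labels perpendicular to $\varepsilon$ at $z$ are pivots at $z$.*
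2. *The star at $z$ is a variant of a pattern star in which $\varepsilon$ has the same label. The perpendicular labels, read away from $\varepsilon$, are those of the pattern star multiplied on the right by an element $\zeta$, which is trivial or a pivot at $z$. If $\zeta=1$, the two stars coincide.*
3. *The star is of kind (J). The edge $\varepsilon$ is vertical and carries a letter or its inverse, and $z$ corresponds to an endpoint of height $1$ of that letter's edge.*

*Proof.* Kinds (H) and (V) give case 1. For the other kinds, compare normal forms in (3). For example, if $\varepsilon$ is the lower edge, its label is a single syllable in a base factor other than $A$. This forces $\alpha=\alpha'=\beta=1$, and then $\zeta=\beta'$. Horizontal labels of kind (J) have at least two syllables. ∎

**Lemma 3.2 (propagation).** *Let $\varepsilon_1,\varepsilon_2$ be opposite sides of a square in an aligned flat region, with labels that agree with the mirror pattern. Let $z_i$ be an endpoint of $\varepsilon_i$, where $z_1,z_2$ are adjacent interior vertices.*

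1. *If $z_1,z_2$ lie on a side line, the edges continuing $\varepsilon_1,\varepsilon_2$ also agree with the mirror pattern.*
2. *Otherwise $z_1,z_2$ are exact, except possibly when the $\varepsilon_i$ are vertical and the $z_i$ have height $1$.*

*Proof.* In the first case the labels are pivots at the $z_i$, so the claim follows from (H) or (V).

In the second case, the exception excludes both the repeated labels and Observation 3.1(3). So the label of $\varepsilon_i$ determines the pattern star in Observation 3.1(2).

Let $\ell$ be the letter or inverse letter on $z_1z_2$ in the mirror pattern. For each $i$, the actual label of $z_1z_2$ is either a pivot at $z_i$, or $\ell\zeta_i$ with $\zeta_i$ trivial or a pivot at $z_i$. The two descriptions agree only if the label is $\ell$ and $\zeta_1=\zeta_2=1$. ∎

**Lemma 3.3.** *Let $z_1,\dots,z_4$ be consecutive interior vertices on a line in a flat region. Suppose the four perpendicular edges on one side carry pivots at their other ends. Then two consecutive $z_i$ form a domino, for an alignment in which their two given edges are spokes.*

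*Proof.* Observation 3.1 applies to each $z_i$, and case 3 does not occur. Case 1 cannot hold at both $z_2$ and $z_3$. So one of them, say $z$, is in case 2.

At least one edge at $z$ along the line has label $\ell\zeta$, with $\ell$ a letter or inverse letter. The other endpoint must then also be in case 2. Comparing normal forms shows that both have $\zeta=1$. Their pattern stars share the letter $\ell$, so they have a common alignment. ∎

**Lemma 3.4.** *Every flat plane contains a domino.*

*Proof.* Suppose first that some vertex is of kind (H) but not (V). We claim that it lies in a horizontal run of at least four such vertices. Lemma 3.3, applied to the next line, then gives a domino.

Let $z_1,\dots,z_n$ be a maximal run with $n\le3$, on a line of type $s$. Let $z_0,z_{n+1}$ be its neighbours, and let $A_i\le M_s$ be the group of vertical pivots at $z_i$, together with $1$. If $z_0z_1$ has label $\xi$, then $z_nz_{n+1}$ has label $\xi^{m_1\cdots m_n}$, where $1\ne m_i\in A_i$.

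The vertices $z_0,z_{n+1}$ are of kinds (V), (R) or (J). So each syllable of $\xi$ lies in a factor $U^{m_0}$, with $U$ a base factor and $m_0\in A_0$. The same reasoning at $z_{n+1}$ gives
$$U^{m_0m_1\cdots m_n}=U^{m_{n+1}}\quad\text{for some }m_{n+1}\in A_{n+1}.$$
Thus $m_0m_1\cdots m_nm_{n+1}^{-1}$ stabilises $U$. By (M), this forces $n=1$, $m_0=m_2=1$, and $U$ to be the base factor of horizontal pivots at $z_1$. This holds for every syllable, so $\xi$ is a pivot at $z_1$, a contradiction. The case of a vertex of kind (V) but not (H) is symmetric.

In the remaining case, each vertex has four pivots or is of kind (R) or (J). Adjacent vertices cannot both have four pivots. So some vertical label involves a letter.

Both ends of any such edge are of kind (R) or (J). Comparing the two expressions (3) shows that its label is exactly a letter or inverse letter. An endpoint corresponding to height at least $2$ is of kind (R), with its position determined by the letter. We can therefore follow the column to the vertices corresponding to heights $3$ and $4$. Both vertical labels at each of these vertices are unchanged in (3), so all four parameters are trivial. These vertices form a domino. ∎

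We record how aligned pieces fit together. A rectangle that agrees with part of one reflected pattern lies in a unique block in the corresponding position. Suppose two such rectangles meet along a side line of type $s$, and lie in $g\Theta(\sigma)$ and $g'\Theta(\sigma)$. The common side edge has the same position in both, so
$$g^{-1}g'=\theta(c)\quad\text{for some }c\in B_s\setminus\{1\}. \tag{4}$$
The blocks are thus adjacent in one copy. By the definition of $\theta$, the label between their adjacent corner squares is $c$.

**Proposition 3.5.** *For every $k\ge1$:*

1. *Two level $k$ copies sharing a flat square of side $3D^k$ are equal. Also, the stabiliser of $\Theta(K)$ is $\theta(G)$.*
2. *A flat half-plane whose boundary line lies in a level $k$ copy is contained in that copy.*
3. *Every flat plane lies in a level $k$ copy.*

*Proof.* The preimage under $\Theta$ of a flat region in $\Theta(K)$ is a Euclidean region, and the squares meeting its interior form a flat region. So the general case follows from $k=1$ by induction.

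(1) Suppose $g\Theta(K)$ and $g'\Theta(K)$ share such a square. It contains a whole block of the first copy. Among the vertices $(x,y)$ of this block with $x,y\in\{3,4\}$, one is interior to a block of the second. The letters at that vertex determine its position. Hence the blocks coincide, and $g\theta(G)=g'\theta(G)$.

(2) Let the boundary line $\lambda$ of the half-plane $H$ lie in the copy $\mathcal A$. By induction on rows, it suffices to show that the first row $\Sigma$ of $H$ lies in $\mathcal A$.

If $\lambda$ runs along block sides, then $\mathcal A$ contains every square having an edge on $\lambda$, and we are done. Otherwise $\lambda$ crosses a bi-infinite strip of blocks, and $\mathcal A$ contains rows $\Sigma^-,\Sigma^+$ on its two sides.

Two rows along $\lambda$ that share a square coincide, because a square is determined by two adjacent edges. We may therefore assume that $\Sigma$ shares no square with $\Sigma^\pm$. Then $\Sigma^-\cup H$ is a flat half-plane. Applying Lemma 3.2 to edges of $\Sigma^-$ shows that $\Sigma$ shares a square with $\Sigma^+$, unless $\lambda$ is horizontal at height $1$.

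In that last case, let $\Sigma^-$ be the row of spokes. Choose coordinates so that it is $0\le y\le1$, and the vertical block sides of $\mathcal A$ are at $x\in D\mathbb Z$. Lemma 3.3 gives a domino of $\Sigma^-\cup H$ on $\lambda$, for a second alignment. Its side lines include $y=0$ and $x\in x_0+D\mathbb Z$, for some $x_0$.

Use Lemma 3.2 to propagate up to height $2$, then sideways, then upwards across $y=D$. The whole band $0\le y\le D+1$ agrees with the second alignment. By (4), the corresponding blocks form the image, under some $g\Theta$, of a flat strip $T$ of width two.

If $D\mid x_0$, the lower blocks are those of $\mathcal A$, so $\Sigma=\Sigma^+$, a contradiction. Hence $D\nmid x_0$. On the other hand $q\mid x_0$, since otherwise the spoke at $x=q$ would be primed in the first alignment and unprimed in the second.

The first alignment now shows that the edges of $\Sigma^-$ at $x\in x_0+D\mathbb Z$ all carry $a'$ or $b'$. By (4), these are the labels in the bottom row of $T$. Lemma 3.3, applied to $T$, then gives two adjacent primed spokes in the pattern. There are none, which proves (2).

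(3) Take a domino from Lemma 3.4. If it is horizontal, propagate it one step to a height between $2$ and $D-1$, obtaining a vertical domino. A vertical domino propagates sideways indefinitely. By (4), a bi-infinite row of the plane lies in a copy. Apply (2) on both sides. ∎

## 4. Proof of Theorem A(2) and A(3)

The complex $K$ contains a flat plane, so $G$ is not hyperbolic.

If $G$ contained $\mathbb Z^2$, the flat torus theorem [BH, II.7.1] would give an element acting as a non-trivial translation on a flat plane. By Proposition 3.5, that plane lies in a unique copy, and the element stabilises the copy. After conjugating, we can pull back by $\Theta$ and $\theta$. This gives another such translation, with length divided by $D$. Iteration is impossible, since a non-trivial translation of the grid has length at least $1$. This proves A(3).

**Lemma 4.1.** *The only almost malnormal subgroup of $G$ containing $\theta(G)$ is $G$.*

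*Proof.* Let $Q$ be such a subgroup. It contains the centraliser of each of its infinite-order elements. It also contains $B_W$, $B_S$ and $gB_Eg^{-1}$, where $g=t^\kappa h$.

By (1), $t$ is the product of the involutions $ha'h^{-1}$ and $b'$. Therefore
$$t^q=(ga'g^{-1})b'\in Q.$$
Since $t$ has infinite order in $B_W*B_E$, we get $t\in Q$. Hence $hah^{-1}\in Q$, and
$$(ab)^q=(hah^{-1})b\in Q.$$
So $ab\in Q$. It follows that $h,g\in Q$ and $B_E\le Q$.

The side word of $N$ is an infinite-order element of $B_W*B_E\le Q$ that centralises $B_N$. So $B_N\le Q$ as well. ∎

Now suppose $G$ is relatively hyperbolic. By (T4), each flat plane lies uniformly close to a unique peripheral coset. Choose a flat plane $\Pi_j$ containing $\Theta^j(\sigma)$.

For $c\in B_s$, the planes $\Pi_j$ and $\theta^j(c)\Pi_j$ share a segment of length $D^j$. For large $j$ they therefore determine the same peripheral coset. So $\theta^j(G)$ lies in a conjugate $Q$ of a peripheral subgroup.

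If $j\ge1$, the preimage of $Q$ under the injective map $\theta^{j-1}$ is almost malnormal and contains $\theta(G)$. By Lemma 4.1, $\theta^{j-1}(G)\le Q$. Descending induction gives $Q=G$, which proves A(2).

## 5. The Floyd boundary of $G$

We will define segments called barriers. A path that crosses a barrier while staying far from it must cross many other barriers. Their number can be made arbitrarily large, while their level increases by a bounded amount. Iterating this gives a lower bound on Floyd length.

Let $d$ be the edge-path metric, $o$ a base vertex, and $I(x,y)$ the convex hull of vertices $x,y$. Write $\pi_{\mathcal A}$ for the nearest-point projection to a convex subcomplex $\mathcal A$.

We use the standard bridge description of two convex subcomplexes $\mathcal A,\mathcal B$ (see [CFI]). The hyperplanes crossing $\pi_{\mathcal A}(\mathcal B)$ are exactly those crossing both. There is an isometrically embedded product
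$$\pi_{\mathcal A}(\mathcal B)\times[0,d(\mathcal A,\mathcal B)]$$
joining $\pi_{\mathcal A}(\mathcal B)$ to $\pi_{\mathcal B}(\mathcal A)$ along shortest paths. If the distance is positive, $\pi_{\mathcal A}(\mathcal B)$ is a tree, because $K$ is two-dimensional.

### 5.1 Overlaps of copies

**Lemma 5.1.** *For every $k\ge1$ there are integers $R_k\ge1$ and $m(k)\ge k$ such that the following hold for every level $k$ copy $\mathcal A$.*

1. *If a convex subcomplex $\mathcal B$ shares at least $R_k$ hyperplanes with $\mathcal A$, then $d(\mathcal A,\mathcal B)<R_k$.*
2. *If moreover $\mathcal B$ is a copy of level $m(k)$, then $\mathcal B\subset\mathcal A$.*

*Proof.* All level $k$ copies are translates of one another, and each has a cocompact stabiliser. So we may fix $\mathcal A$ and take limits.

If (1) failed, bridges would give arbitrarily large flat squares meeting $\mathcal A$ in exactly one side. A limit would contradict Proposition 3.5(2).

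Suppose (2) fails. Then for every $m\ge k$ there are level $m$ copies $\mathcal B\not\subset\mathcal A$ with $\pi_{\mathcal B}(\mathcal A)$ of arbitrarily large diameter. By (1), they are at uniformly bounded distance from $\mathcal A$.

A sufficiently long CAT(0) geodesic in $K$ crosses a hyperplane carrier completely, and hence meets some square in a segment of length at least $1/2$. Rescaling, we can choose $\mathcal B$ so that $\pi_{\mathcal B}(\mathcal A)$ meets a level $m$ block of $\mathcal B$ in a possibly degenerate rectangle of diameter at least $D^m/2$.

This rectangle contains a straight segment of length $\lfloor D^m/3\rfloor$. The segment is a side of a flat square $S_m$ in the block. Attaching the bridge to $S_m$ gives a flat rectangle with one side in $\mathcal A$.

Centre these rectangles near the midpoints of those sides and let $m\to\infty$. A limit is a half-plane with boundary in $\mathcal A$, so it lies in $\mathcal A$. Thus some $S_m$ shares a square of side $3D^k$ with $\mathcal A$. By Proposition 3.5(1), $\mathcal A$ is the level $k$ copy containing $\mathcal B$, a contradiction. ∎

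### 5.2 Points at infinity

Fix a non-principal ultrafilter. All statements about sequences are understood along it. A sequence $x=(x_n)$ of vertices is either constant along the ultrafilter or tends to infinity. In the second case we call it an *infinite point*.

For infinite points $x,y$ and a copy $\mathcal A$ of any level, write:

- $x\approx y$ if $d(o,I(x_n,y_n))\to\infty$;
- $x\in\partial\mathcal A$ if $\pi_{\mathcal A}x$ is infinite;
- $x\sim_k y$ if $x\approx y$, or if $x,y\in\partial\mathcal A$ for some level $k$ copy $\mathcal A$.

If $x\in\partial\mathcal A$, then $x\approx\pi_{\mathcal A}x$. This is because $\pi_{\mathcal A}x$ lies on a geodesic from any fixed vertex of $\mathcal A$ to $x$.

**Lemma 5.2.** *Let $\mathcal A$ have level $k$. If $x\approx y$ and $x\notin\partial\mathcal A$, then $d(\pi_{\mathcal A}x,\pi_{\mathcal A}y)<R_k$. In particular, $\approx$ preserves membership in $\partial\mathcal A$.*

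*Proof.* Otherwise $I(x_n,y_n)$ shares $R_k$ hyperplanes with $\mathcal A$. By Lemma 5.1 and the bridge description, it passes within $R_k$ of the fixed vertex $\pi_{\mathcal A}x$. ∎

**Lemma 5.3.** *If $x_0\sim_{m(k)}x_1\sim_{m(k)}\dots\sim_{m(k)}x_l$ is a finite chain of infinite points, then $x_0\sim_kx_l$.*

*Proof.* We first show that $\sim_{m(k)}$ preserves membership in $\partial\mathcal A$, for each level $k$ copy $\mathcal A$. For $\approx$ this is Lemma 5.2.

Suppose instead that $x,y\in\partial\mathcal B$, with $\mathcal B$ of level $m(k)$, and that $x\in\partial\mathcal A$. Then $\pi_{\mathcal B}x\in\partial\mathcal A$, so $\pi_{\mathcal A}(\mathcal B)$ is infinite. Hence $\mathcal B\subset\mathcal A$ and $y\in\partial\mathcal A$.

So we may assume that no point of the chain lies in the boundary of a level $k$ copy. Every link of the chain is then of the form $\approx$. It remains to show that $x\approx y\approx z$ implies $x\approx z$ for such points.

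Let $\mu$ and $\mu'$ be the medians of $(o,x,y)$ and $(o,y,z)$. Both are infinite. Let $p$ be the median of $(o,\mu,\mu')$. Every hyperplane separating $o$ from $p$ separates $o$ from both $x$ and $z$. So $x\approx z$ if $p$ is infinite.

Suppose $p$ is fixed. Every hyperplane separating $p$ from $\mu$ crosses every hyperplane separating $p$ from $\mu'$, since $o,\mu,\mu',y$ lie in the four quadrants. In the limit we obtain a flat quadrant at $p$.

By Proposition 3.5(3) and compactness, each square of side $4D^k$ far enough from the boundary of this quadrant lies in a level $k$ copy. By Proposition 3.5(1), these copies all coincide. Infinitely many hyperplanes crossing this copy separate $o$ from $x$. So $x$ lies in its boundary, a contradiction. ∎

### 5.3 Barriers

Put $k_1=m(1)$, $k_2=m(k_1)$ and $L=3\max(R_1,R_{k_1})$. A *barrier* is a geodesic edge path of length $3L$ such that no level $k_1$ copy is crossed by more than $2L$ of its hyperplanes.

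A *chart of level $j\ge0$* is a map $\Phi=g\Theta^j$. Charts are closed under composition. Since $D$ is odd, $\Phi$ sends each hyperplane into a hyperplane.

For a vertex $x$, let $p_\Phi x$ be the vertex separated from $\Phi^{-1}\pi_{\Phi(K)}x$ by no hyperplane. A hyperplane separates $p_\Phi x$ from $p_\Phi y$ exactly when the hyperplane containing its $\Phi$-image separates $x$ from $y$. Thus, up to repeated vertices, $p_\Phi$ sends paths to paths and geodesics to geodesics. Also
$$p_{\Phi\Psi}=p_\Psi p_\Phi,\qquad d(\Phi p_\Phi x,\pi_{\Phi(K)}x)<D^j. \tag{5}$$

Let $z$ be a vertex. We say that a pair $x,y$, or a path with these endpoints,

- *crosses at $(\Phi,z)$* if some geodesic between $p_\Phi x$ and $p_\Phi y$ contains a barrier with endpoint $z$;
- *leaves from $(\Phi,z)$* if one of $p_\Phi x,p_\Phi y$ equals $z$ and the other is at distance at least $L$ from it.

In both cases the *location* is $\Phi(z)$.

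**Lemma 5.4.** *If $x\sim_{k_1}y$, then $x,y$ neither crosses at $(\mathrm{id},z)$ nor leaves from $(\Theta,z)$, for any fixed vertex $z$.*

*Proof.* If $x\approx y$, this follows from the definition and Lemma 5.2. So suppose $x,y\in\partial\mathcal B$, with $\mathcal B$ of level $k_1$.

Take a fixed segment on a geodesic from $x$ to $y$, and consider its hyperplanes that separate $\mathcal B$ from $y$. The intersection of their half-spaces containing $y$ has infinite projection to $\mathcal B$. By Lemma 5.1(1), there are fewer than $R_{k_1}$ such hyperplanes. The same holds for $x$. So fewer than $L$ hyperplanes of the segment miss $\mathcal B$, and it is not a barrier.

Suppose $x,y$ leaves from $(\Theta,z)$, say with $p_\Theta x=z$. Put $\mathcal A=\Theta(K)$. Then $x\notin\partial\mathcal A$, so $\mathcal B\not\subset\mathcal A$, and $\pi_{\mathcal A}(\mathcal B)$ has diameter less than $R_1$. Apply Lemma 5.2 to $\pi_{\mathcal B}x\approx x$ and $\pi_{\mathcal B}y\approx y$. This gives
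$$d(p_\Theta x,p_\Theta y)\le d(\pi_{\mathcal A}x,\pi_{\mathcal A}y)<3R_1\le L,$$
a contradiction. ∎

**Lemma 5.5.** *If infinite points $x,y$ cross at no fixed $(\Phi,z)$ of level less than $k_2$, then $x\sim_{k_2}y$.*

*Proof.* Suppose $x\not\approx y$. Then geodesics from $x_n$ to $y_n$ through a fixed vertex $v$ converge to a bi-infinite geodesic containing no barrier.

Each segment of length $3L$ of this geodesic has more than $2L$ hyperplanes crossing some level $k_1$ copy. The copies for consecutive segments share more than $L$ hyperplanes. By Lemma 5.1(2), they all lie in one level $1$ copy $\Phi(K)$.

It follows that $p_\Phi x$ and $p_\Phi y$ are infinite. A geodesic between them passes through $p_\Phi v$, so $p_\Phi x\not\approx p_\Phi y$. Repeat the argument with this pair. After $k_2$ steps, $x$ and $y$ lie in the boundary of one level $k_2$ copy. ∎

**Lemma 5.6.** *For every integer $\nu\ge2$ there is $r\ge1$ with the following property. Let the path $\gamma$ either cross at $(\mathrm{id},z)$ or leave from $(\Theta,z)$, and let $v$ be the location. If $\gamma$ avoids the $r$-ball about $v$, then it has $\nu$ non-overlapping subpaths, each of which crosses at some $(\Psi,z')$ with level less than $k_2$ and location within $r$ of $v$.*

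*Proof.* Otherwise take a counterexample $\gamma_n$ for each $r=n$. Translate by $G$ in the first case and by $\theta(G)$ in the second. After passing to a subsequence, the case and the vertex $z$ are fixed.

Call a subpath *good* if it crosses as in the conclusion. Repeatedly cut off a shortest good initial subpath of $\gamma_n$. This happens fewer than $\nu$ times. Separating the last edge from each of these subpaths divides $\gamma_n$ into at most $2\nu$ pieces, each of which is a single edge or is not good.

The division points define infinite points. Consecutive ones are related by $\sim_{k_2}$: this is clear for single edges, and otherwise follows from Lemma 5.5. By Lemma 5.3, the endpoints are related by $\sim_{k_1}$. This contradicts Lemma 5.4. ∎

### 5.4 Proof of Theorem A(1)

Fix $\alpha>1$. Since $k_2$ does not depend on $\nu$, we can choose $\nu\ge D^{\alpha k_2}$. Take $r$ from Lemma 5.6.

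**Claim.** *Let $\gamma$ cross at $(\Phi,z)$, where $\Phi$ has level $j$. Then one of the following holds.*

1. *$\gamma$ has an edge within $2rD^j$ of $\Phi(z)$.*
2. *$\gamma$ has $\nu$ non-overlapping subpaths, each crossing at level at most $j+k_2$, with location within $2rD^j$ of $\Phi(z)$.*

Apply Lemma 5.6 to $p_\Phi\gamma$. If this path avoids the $r$-ball about $z$, the resulting subpaths lift to $\gamma$ and give the second alternative, by (5). Otherwise it contains a vertex $z_1$ of that ball. Its endpoints are at least $2L$ apart, so a subpath $\gamma_1$ of $\gamma$ leaves from $(\Phi,z_1)$.

If $j=0$, this gives the first alternative. If $j>0$, write $\Phi=\Phi'\Theta$. The path $p_{\Phi'}\gamma_1$ leaves from $(\Theta,z_1)$, and by (5) its endpoints are at least $D(L-2)\ge2L$ apart. Apply Lemma 5.6 to it. We obtain either the second alternative or a subpath leaving from some $(\Phi',z_2)$.

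Continue, lowering the level each time. The location moves by at most $r(D^j+D^{j-1}+\dots+1)\le2rD^j$ in total. This proves the claim.

Now let $\gamma$ be any path that crosses at $(\mathrm{id},z)$. Iterating the claim gives a finite rooted tree of subpaths, in which every non-leaf has exactly $\nu$ children. A leaf of depth $n$ provides an edge whose distance from $z$ is at most
$$2r\sum_{i=0}^{n}D^{ik_2}\le4rD^{nk_2}.$$
Different leaves are non-overlapping subpaths. So for $f(n)=(1+n)^{-\alpha}$ and base vertex $z$,
$$\operatorname{length}_f(\gamma)\ \ge\ (5r)^{-\alpha}\sum_{\text{leaves}}\nu^{-\text{depth}}\ =\ (5r)^{-\alpha}. \tag{6}$$

It remains to find a barrier on a bi-infinite geodesic. Take the row through $\sigma$ with labels alternating $a',b'$, and let $\lambda$ be the $\Theta$-image of its bottom line. The row through $\sigma$ along $\lambda$ has labels spelling powers of $t$. Hence $t\lambda=\lambda$, and
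$$\lambda\subset\Theta(K)\cap t\Theta(K).$$

The square $t\sigma$ is a non-corner square of $\Theta(\sigma)$. So $t\notin\theta(G)$, and the two copies are distinct. If a level $k_1$ copy shared more than $2L$ hyperplanes with $\lambda$, it would lie in both of them by Lemma 5.1(2). This contradicts Proposition 3.5(1). So every segment of $\lambda$ of length $3L$ is a barrier.

By (6), the two ends of $\lambda$ give distinct Floyd boundary points of the $1$-skeleton of $K$. For polynomial $f$, the boundary is a quasi-isometry invariant [GP, Lemma 2.5]. Thus $\partial_fG$ has at least two points for every finite generating set.

If it had exactly two points, $G$ would have two ends and would be virtually cyclic. This is impossible, as $G$ is not hyperbolic. Theorem A is proved. ∎

## 6. Exponential Floyd functions

This section proves Theorem B and is independent of the preceding construction.

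### 6.1 The group

Let $H$ have generators $t_j$ $(j\ge0)$ and $z_i$ $(i\ge1)$. The relations say that the $z_i$ are commuting involutions and that $[z_i,t_j]=1$ for $i\le j$. Put $Z_j=\langle z_1,\dots,z_j\rangle$ and $V_j=Z_j\times\langle t_j\rangle$. Then
$$H=V_0*_{Z_0}V_1*_{Z_1}V_2*_{Z_2}\cdots.$$
For $j\ge1$ put $d_j=t_{j-1}^{-1}t_jt_{j-1}$. Let $\Lambda\le H$ be generated by all the $z_j$ and $d_j$.

Adjoin to $\Lambda$ stable letters conjugating $d_1$ to $d_1^2$ and to each $d_j$. The Higman–Neumann–Neumann construction [LS, IV.3.1] embeds the resulting group in a two-generator group $P_0$, with the $i$-th listed generator having length $O(i)$. In $P_0$ we therefore have
$$|z_j|=O(j),\qquad |d_j^n|=O\bigl(j+\log(1+|n|)\bigr).$$

Define
$$P=P_0\times\mathbb Z,\qquad \Gamma=H*_\Lambda P.$$
Since $t_j=t_{j-1}d_jt_{j-1}^{-1}$, the group $\Gamma$ is generated by $t_0$ and finitely many generators of $P$. In this word metric, $|t_j|\le2|t_{j-1}|+O(j)$, so $|t_j|=O(2^j)$. Putting $N_j=2^{2^j}$, we get
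$$|t_j^nz_j^\epsilon|\le C\,2^j\qquad(j\ge1,\ |n|\le N_j,\ \epsilon\in\{0,1\}) \tag{7}$$
for a constant $C$.

### 6.2 It is not relatively hyperbolic

Suppose $\Gamma$ is hyperbolic relative to proper subgroups. The central factor $\mathbb Z$ of $P$ lies in a $\mathbb Z^2$, and hence in a conjugate $Q$ of a peripheral subgroup. Almost malnormality gives $P\le Q$.

There is a bound on the orders of the finite groups $Q\cap gQg^{-1}$ with $g\notin Q$. Otherwise, cocompactness on pairs would give distinct finite-order elements fixing pairs of boundary points that converge to two distinct points. Along a subsequence, these limits would be the attracting and repelling points of the sequence. That forces its late terms to have infinite order.

Since $Z_j\le Q\cap t_jQt_j^{-1}$ has order $2^j$, we get $t_j\in Q$ for large $j$. If $t_j\in Q$ and $j\ge1$, then $Q\cap t_{j-1}Qt_{j-1}^{-1}$ contains the infinite-order element $t_j$, so $t_{j-1}\in Q$. Thus $t_0\in Q$ and $Q=\Gamma$, a contradiction.

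### 6.3 A function with exponentially small gradient

In the Bass–Serre tree of $H$, a vertex $gV_j$ of level $j\ge1$ has *upper edges* $gt_j^nZ_j$ and *lower edges* $gt_j^nz_j^\epsilon Z_{j-1}$. We construct a real function $c$ on the edges, with $c(Z_0)=1$ and
$$c(gZ_j)=c(gZ_{j-1})-c(gt_jZ_{j-1})\qquad(g\in H,\ j\ge1). \tag{8}$$
At one vertex, any function $\eta:\mathbb Z\to\mathbb R$ gives a solution. Put $\eta(n)$ on both lower edges with exponent $n$, and $\eta(n)-\eta(n+1)$ on the upper edge with exponent $n$.

Work outwards from the edge $Z_0$. At a vertex of level $0$, give all new edges the value $0$. Suppose we reach a vertex of level $j\ge1$ along an edge with representative $g$ and value $v$.

- If it is a lower edge, use $\eta(n)=v\max(0,1-|n|/N_j)$.
- If it is an upper edge, use the same formula for $n\le0$, and $\eta(n)=0$ for $n>0$.

In both cases, new lower edges have absolute value at most $|v|$, and new upper edges have absolute value at most $|v|/N_j$. Non-zero values occur only for $|n|\le N_j$.

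Suppose $g\ne1$ and $c(gZ_0)\ne0$. The path from the edge $Z_0$ to the edge $gZ_0$ visits vertices of levels $j_1,\dots,j_l\ge1$, with $j_1=j_l=1$. Let $T$ be the sum of $2^j$ over all its ascents from a level $j$ to $j+1$. Then $|c(gZ_0)|\le2^{-T}$.

There are as many descents from $j+1$ to $j$ as ascents from $j$ to $j+1$. Hence $\sum_i2^{j_i}=3T+2$, and (7) gives $|g|\le C(3T+2)$. Consequently there is $\lambda<1$ with
$$|c(gZ_0)|\le2\lambda^{|g|}\qquad(g\in H). \tag{9}$$

Define $c_j\in\mathbb R^\Gamma$ by $c_j(g)=c(gZ_j)$ on $H$, and by zero elsewhere. Let $\Gamma$ act on $\mathbb R^\Gamma$ by $(k\psi)(g)=\psi(gk)$. Since $c_j$ is $Z_j$-invariant, the assignments $\beta(t_j)=c_j$ and $\beta(z_i)=0$ define a cocycle on $H$, meaning that $\beta(gk)=\beta(g)+g\beta(k)$.

Equation (8) says that $\beta(t_jt_{j-1})=\beta(t_{j-1})$, so $\beta(d_j)=0$. Thus $\beta$ vanishes on $\Lambda$, and it extends to $\Gamma$ with $\beta(P)=0$.

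Set $\varphi(g)=\beta(g)(1)$. Then $\varphi(gs)-\varphi(g)=\beta(s)(g)$. By (9), $\varphi$ is Lipschitz for the Floyd metric with function $\lambda^n$, so it extends to the compact Floyd completion. It takes the constant values $0$, $1$ and $1/4$ on the infinite sets $P$, $t_0P$ and $t_1P$. The boundary therefore has at least three points.

Finally, every Floyd function satisfies $f(n)\ge f(0)\mu^n$ for some $\mu>0$. Choose $k$ with $\lambda^k\le\mu$, and take the ball of radius $k$ as a new generating set. Across a new edge at distance $n$ from the identity, $\varphi$ changes by at most $2k\lambda^{k(n-2)}=O(f(n))$. So $\partial_f\Gamma$ is non-trivial, and Theorem B is proved. ∎

## References

[Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AGM] I. Agol, D. Groves, J. Manning, *An alternate proof of Wise's malnormal special quotient theorem*, Forum Math. Pi 4 (2016).

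[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[CFI] I. Chatterji, T. Fernós, A. Iozzi, *The median class and superrigidity of actions on CAT(0) cube complexes*, J. Topol. 9 (2016).

[DM] S. Das, M. Mj, *Controlled Floyd separation and non relatively hyperbolic groups*, arXiv:1408.0879.

[DS] C. Druţu, M. Sapir, *Tree-graded spaces and asymptotic cones of groups*, Topology 44 (2005).

[Du] M. Dunwoody, *An inaccessible group*, LMS Lecture Note Ser. 181, 1993.

[Fl] W. Floyd, *Group completions and limit sets of Kleinian groups*, Invent. Math. 57 (1980).

[Ge] V. Gerasimov, *Floyd maps for relatively hyperbolic groups*, Geom. Funct. Anal. 22 (2012).

[GP] V. Gerasimov, L. Potyagailo, *Quasi-isometric maps and Floyd boundaries of relatively hyperbolic groups*, J. Eur. Math. Soc. 15 (2013); arXiv:0908.0705.

[Gr] M. Gromov, *Asymptotic invariants of infinite groups*, LMS Lecture Note Ser. 182, 1993.

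[Ka] A. Karlsson, *Free subgroups of groups with non-trivial Floyd boundary*, Comm. Algebra 31 (2003).

[KP] J. Kari, P. Papasoglu, *Deterministic aperiodic tile sets*, Geom. Funct. Anal. 9 (1999).

[Le] I. Levcovitz, *Thick groups have trivial Floyd boundary*, arXiv:1811.12694.

[LS] R. Lyndon, P. Schupp, *Combinatorial group theory*, Springer, 1977.

[Ma] B. Martelli, *A 4-dimensional pseudo-Anosov homeomorphism*, arXiv:2511.10530.

[Mo] S. Mozes, *Tilings, substitution systems and dynamical systems generated by them*, J. Analyse Math. 53 (1989).

[MS] A. Martin, M. Steenbock, *A combination theorem for cubulation in small cancellation theory over free products*, Ann. Inst. Fourier 67 (2017).

[OOS] A. Olshanskii, D. Osin, M. Sapir, *Lacunary hyperbolic groups*, Geom. Topol. 13 (2009).

[Os] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).

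[Ro] R. Robinson, *Undecidability and nonperiodicity for tilings of the plane*, Invent. Math. 12 (1971).

[Su] B. Sun, *Non-elementary convergence groups are acylindrically hyperbolic*, arXiv:1612.00134.

[SW] M. Sageev, D. Wise, *Periodic flats in CAT(0) cube complexes*, Algebr. Geom. Topol. 11 (2011).

[Wi] D. Wise, *The structure of groups with a quasiconvex hierarchy*, Ann. of Math. Stud. 209, 2021.

[Ya] W. Yang, *Peripheral structures of relatively hyperbolic groups*, arXiv:1101.2990.
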